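# One-sided weights in higher dimensions: the maximal operator and causal singular integrals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1<p<\infty$. We show that the one-sided Muckenhoupt condition $A_p^+$ characterizes the weighted weak type $(p,p)$ of the one-sided maximal operator on $\mathbb R^d$ exactly when $d\le3$, and the strong type exactly when $d=1$. Nevertheless, causal Calderón–Zygmund operators satisfy the sharp $A_p^+$ bound in every dimension. The positive results come from a refinement of the causal sparse domination of Hytönen and Rosén.

## 1. Introduction

The one-sided maximal operator on $\mathbb R^d$ is
$$M^+f(x)=\sup_{h>0}h^{-d}\int_{x+[0,h]^d}|f|.$$
Throughout, $1<p<\infty$, a weight satisfies $0<w<\infty$ a.e., and $\sigma=w^{1-p'}$. We write $w\in A_p^+$ if
$$[w]=\sup_{z\in\mathbb R^d,\ h>0}h^{-dp}\,w\big(z-[0,h]^d\big)\,\sigma\big(z+[0,h]^d\big)^{p-1}<\infty .$$
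Testing on truncations of $\sigma 1_{z+[0,h]^d}$ shows that this condition is necessary for $M^+:L^p(w)\to L^{p,\infty}(w)$. The problem is whether it is sufficient, for the weak or for the strong type.

### Previous results

- For $d=1$, Sawyer [S] proved that it suffices for both.
- For $d=2$, Forzani, Martín-Reyes and Ombrosi [FMO] proved the weak type, even for pairs of weights. Lerner and Ombrosi [LO] record the strong type as an open problem and obtain partial results.
- For $d\ge3$, weak and restricted weak type estimates are known for smaller, dyadic operators (Ombrosi [O], Berra [B]).
- Wang [W] recently disproved the *two-weight* weak type characterization for $d\ge3$. He also reports a one-weight counterexample of Ombrosi and Nazarov for $p=1$, $d=3$. These results leave the one-weight problem for $p>1$ open.

For one-sided singular integrals on the line, weighted bounds go back to Aimar, Forzani and Martín-Reyes [AFM]. The sharp bound was conjectured by Chen, Han and Lacey [CHL], proved up to a logarithm for $p=2$ in [GPW], and proved in full by Lerner [L2] and by Wu and Xie [WX]. These results are one-dimensional.

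### New results

**Theorem A.**

(a) *If $d=3$, then $M^+:L^p(w)\to L^{p,\infty}(w)$ is bounded if and only if $w\in A_p^+$.*

(b) *If $d\ge4$, there is $w\in A_p^+$ for which this weak type inequality fails, even on indicator functions.*

(c) *If $d\ge2$, there is $w\in A_p^+$ for which $M^+$ is unbounded on $L^p(w)$.*

(d) *In every dimension, $w\in A_p^+$ implies that $M^+$ is bounded on $L^q(w)$ for all $q>p$.*

Together with [S, FMO], this answers both questions in all dimensions. By (c) and (d), the implication $w\in A_p^+\Rightarrow w\in A^+_{p-\varepsilon}$ fails for $d\ge2$.

A *causal Calderón–Zygmund operator* is an $L^2$-bounded operator $T$, represented off the support by a kernel $K$, such that $K(x,y)=0$ unless $y-x\in[0,\infty)^d$ and, for some $\delta>0$,
$$|K(x,y)|\le \frac{C}{|x-y|^{d}},\qquad |K(x,y)-K(x,y')|+|K(y,x)-K(y',x)|\le \frac{C|y-y'|^\delta}{|x-y|^{d+\delta}}$$
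whenever $|y-y'|\le|x-y|/2$.

**Theorem B.** *In every dimension, every causal Calderón–Zygmund operator satisfies*
$$\|Tf\|_{L^p(w)}\le C_{T,p}\,[w]^{\max\{1,\,1/(p-1)\}}\|f\|_{L^p(w)}.$$
*The exponent is optimal.*

For $d=1$ this is contained in [L2, WX]. For $d\ge2$ even the boundedness is, to our knowledge, new. By Theorem A(c), it cannot be obtained by comparing $T$ with $M^+$.

### Method

Hytönen and Rosén [HR] run Lerner's stopping time on only part of each cube. They pass to the remaining children unconditionally and control the error by causality and the size of the kernel. Their choice of that part is geometric, and the resulting averages are not strictly causal.

We let the function make the choice. We use the stopping time on *flat* cubes, where a strictly forward average controls the full average. On the other, *steep*, cubes we pass to all children. Steep cubes need not be sparse, but they are sparse at each fixed level of the averages (Lemma 1). Applied to $f$, this dichotomy gives Theorem B. Applied to $w$ and $\sigma$, it gives Theorem A(a).

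## 2. Preliminaries

Rectangles are axis-parallel, and their boundaries are ignored. We write $f(E)=\int_Ef$ and $\langle f\rangle_E=f(E)/|E|$. The rectangle $\lambda R$ is the concentric dilate of $R$, and $M$ is the uncentred maximal operator over cubes. A family of sets is *nested* if any two members are disjoint or one contains the other. Implicit constants are independent of $w$ in Sections 2–5, except in (2.5).

### Rectangles

For a dyadic interval $I=[n,n+1)\ell$ put $I^+=[n+2,n+4)\ell$ and $I^-=[n-3,n-1)\ell$. For a dyadic rectangle $R=\prod I_i$ put $R^\pm=\prod I_i^\pm$.

Let $h_R$ be the longest side of $R$ and $2^{-m_R}h_R$ the shortest. Let $Q_R\supset R$ be the dyadic cube of side $h_R$. The *shape* of $R$ is $(|I_i|/h_R)_i$, and $m_R$ is its *eccentricity*. At most $(m+1)^d$ shapes have eccentricity $m$. Note that
$$(x,y)\in R\times R^+\ \Longrightarrow\ |I_i|<y_i-x_i<4|I_i|\quad\text{for all }i.\tag{2.1}$$

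If $\hat I$ is the parent of $I$, then $\hat I^+$ starts no later than $I^+$ ends. Hence the intervals $I^+$ with $I\ni s$ cover $(s,\infty)$, and the rectangles $R^+$ with $R\ni x$ cover $x+(0,\infty)^d$. Summing a geometric series gives, for $f\ge0$,
$$M^+f(x)\lesssim\sup_{h\in2^{\mathbb Z}}h^{-d}\sum_{R\ni x,\ h_R=h}f(R^+).\tag{2.2}$$

### Weights

Let $w\in A_p^+$. Then $w$ and $\sigma$ are locally integrable, $[w]\ge1$, and
$$w(X)\sigma(Y)^{p-1}\lesssim[w]h^{dp}\quad\text{if } X\subset z-[0,Ch]^d,\ Y\subset z+[0,Ch]^d.\tag{2.3}$$

Put $\kappa_w=[w]$ and $\kappa_\sigma=[w]^{p'-1}$. If $Q=z-[0,h]^d$ and $Q'=z+[0,h]^d$, then
$$\langle w\rangle_Q\le[w]\langle\sigma\rangle_{Q'}^{1-p}\le[w]\langle w^{1/2}\rangle_{Q'}^2,$$
and symmetrically for $\sigma$. Applying this to the children of an arbitrary cube $Q$ gives
$$\langle u\rangle_Q\lesssim\kappa_u\langle u^{1/2}\rangle_{2Q}^2,\qquad u\in\{w,\sigma\}.\tag{2.4}$$

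By the Gehring–Giaquinta–Modica lemma [G, Ch. V], (2.4) implies $\langle u^{r}\rangle_Q^{1/r}\le C\langle u\rangle_{2Q}$ for some $r>1$. So there are $C,\epsilon>0$, depending on $d,p,[w]$, such that
$$u(Z)\le C(|Z|/|Q|)^\epsilon\,u(2Q),\qquad Z\subset Q.\tag{2.5}$$

### Two standard tools

*Carleson embedding.* If $\mathcal E$ is a nested family and $\sum_{E'\subset E}u(E')\le\Lambda u(E)$ for all $E\in\mathcal E$, then for $1<r<\infty$ and $\psi\ge0$,
$$\sum_{E\in\mathcal E}u(E)^{1-r}\Big(\int_E\psi u\Big)^r\le C_r\Lambda\int\psi^ru .$$

*Lerner's recursion* [L1, proof of Theorem 3.1]. Put $T_Qf=1_QT(f1_{3Q})$. For bounded $f$ and a dyadic cube $Q$, there are disjoint dyadic cubes $P_k\subset Q$ with $\sum|P_k|\le|Q|/2$ and
$$|T_Qf|\le C_T\langle|f|\rangle_{3Q}1_Q+\sum_k|T_{P_k}f|\quad\text{a.e.}\tag{2.6}$$

## 3. Steep cubes

Let $C_0=2\cdot6^d$ and $\eta=1/(2C_0)$. Given a locally integrable $f\ge0$, call a dyadic cube $Q$ *steep* for $f$ if
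$$\langle f\rangle_{Q^+}<\eta\langle f\rangle_{9Q},$$
and *flat* otherwise.

**Lemma 1.** *Let $m\ge0$. To each steep cube $Q$ attach a family $\mathcal Y(Q)$ of rectangles contained in $9Q$, with uniformly bounded overlap and with all sides at least $2^{-m}\ell(Q)$. Then, for every $t>0$ and every dyadic cube $P$,*
$$\sum_{Q\subset P\ \mathrm{steep}}\ \ \sum_{Y\in\mathcal Y(Q):\ t<\langle f\rangle_Y\le2t}|Y|\lesssim(m+1)|P|.$$

*Proof.* Write $b(Q)=\langle f\rangle_{9Q}$.

*Step 1.* Fix $s>0$. Consider any pairs $(Q,Y)$ with $Q\subset P$ that satisfy the geometric hypotheses, together with $b(Q)>C_0s$ and $\langle f\rangle_Y\le s$. We claim that $\sum|Y|\lesssim(m+1)|P|$.

Let $Z(Y)=\frac12Y\cap\{M(f1_Y)\le C_0s\}$. Since $M$ has weak $(1,1)$ norm at most $3^d$, we have $|Z(Y)|\ge2^{-d-1}|Y|$.

Suppose $x\in Z(Y)\cap Z(Y')$ for two pairs $(Q,Y)$ and $(Q',Y')$. If $36\ell(Q')\le2^{-m}\ell(Q)$, then $x\in9Q'\subset Y$. This forces $b(Q')\le C_0s$, a contradiction. So only $O(m+1)$ side lengths occur at $x$, each for boundedly many pairs. All the sets $Z(Y)$ lie in $9P$, and the claim follows.

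*Step 2.* A steep cube with $s<b(Q)\le2s$ has $\langle f\rangle_{Q^+}\le s/C_0$. Step 1 with $Y=Q^+$ therefore gives
$$\sum_{Q\subset P\ \mathrm{steep},\ s<b(Q)\le2s}|Q|\lesssim|P|.$$

*Step 3.* In the sum to be estimated, Step 1 handles the cubes with $b(Q)>2C_0t$. If $2^{-k}C_0t<b(Q)\le2^{1-k}C_0t$ with $k\ge0$, the inner sum is at most $t^{-1}\sum_Y f(Y)\lesssim2^{-k}|Q|$. Apply Step 2 and sum over $k$. ∎

The next lemma is a form of the one-third trick.

**Lemma 2.** *The dyadic rectangles of a fixed shape of eccentricity $m$ can be split into $O(m+1)$ classes, with enlargements*
$$R\subset R^\flat\subset2R,\qquad R^+\subset R^\sharp\subset\tfrac32R^+,$$
*so that for distinct $R,S$ in one class:*

(i) *if $h_S=h_R$, then $S^\flat\cup S^\sharp$ is disjoint from $R^\flat\cup R^\sharp$;*

(ii) *if $h_S<h_R$, then each of $R^\flat,R^\sharp$ either contains $100Q_S$ or is disjoint from it.*

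*Proof.* Write $R=\prod[n_i,n_i+1)\ell_i$ and $Q_R=\prod[k_i,k_i+1)h_R$, and let $L=2^{10}$. A class is specified by the residues of $n_i$ modulo $5$, of $k_i$ modulo $L$, and of $\log_2h_R$ modulo $m+10$.

Put $t_i=0$ if $\operatorname{dist}(k_i,L\mathbb Z)\ge L/6$, and $t_i=1/3$ otherwise. Then $t_i$ depends only on the class, and $\operatorname{dist}(k_i,L(\mathbb Z\pm t_i))\ge L/6$. Define
$$R^\flat=\prod[n_i-t_i,\,n_i+1+t_i)\ell_i,\qquad R^\sharp=\prod[n_i+2-t_i,\,n_i+4+t_i)\ell_i .$$

The residues modulo $5$ give (i). If $h_S<h_R$, then $\ell_i/(Lh_S)\in\{1,2,4,\dots\}$. Hence the endpoints of the $i$th sides of $R^\flat$ and $R^\sharp$ lie in $Lh_S(\mathbb Z\pm t_i)$. This set misses the $i$th side of $100Q_S$, which gives (ii). ∎

The sets $R^\flat$ and $R^\sharp$ are disjoint and lie in $9Q_R$. By (2.3),
$$w(R^\flat)\sigma(R^\sharp)^{p-1}\lesssim[w]h_R^{dp}.\tag{3.1}$$
Let $\circ$ denote a fixed one of $\flat,\sharp$. Within a class, the sets $R^\circ$ are nested, and $S^\circ\subsetneq R^\circ$ implies $100Q_S\subset R^\circ$.

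For $\Lambda\ge1$, call a family $\mathcal R$ of dyadic rectangles *$\Lambda$-Carleson* if
$$\sum_{R\in\mathcal R,\ Q_R\subset P}|R|\le\Lambda|P|\quad\text{for all dyadic cubes }P.$$
Call it *$\Lambda$-Carleson on the levels of* $(\alpha_R)$ if each subfamily $\{R:t<\alpha_R\le2t\}$ is $\Lambda$-Carleson.

A $\Lambda$-Carleson subfamily of a class satisfies
$$\sum_{S\in\mathcal R,\ S^\circ\subset R^\circ}|S|\lesssim\Lambda|R|\qquad(R\in\mathcal R),\tag{3.2}$$
as one sees by summing over the maximal dyadic cubes in $R^\circ$. Conversely, (3.2) implies that $\mathcal R$ is $C\Lambda$-Carleson, because the maximal sets $R^\circ$ with $Q_R\subset P$ are disjoint subsets of $9P$.

**Lemma 3.** *Let $u\in\{w,\sigma\}$. Suppose $\mathcal R$ lies in one class and is $\Lambda$-Carleson on the levels of $\langle u\rangle_{R^\circ}$. Then for every rectangle $\Omega$,*
$$\sum_{R\in\mathcal R,\ 100Q_R\subset\Omega}u(R^\circ)\lesssim\Lambda\kappa_u\,u(\Omega).$$

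*Proof.* Consider the maximal dyadic cubes $P$ with $100P\subset\Omega$. On $18P$ the distance to $\Omega^c$ is comparable to $\ell(P)$, so the cubes $18P$ have bounded overlap. It therefore suffices to bound the sum over $Q_R\subset P$ by $C\Lambda\kappa_u u(18P)$.

Let $N=\sup_{R\in\mathcal R,\,Q_R\subset P}\langle u\rangle_{R^\circ}1_{R^\circ}$, which is supported in $P'=9P$. Applying (3.2) on each level gives
$$\sum_{Q_R\subset P} u(R^\circ)\lesssim\Lambda\sum_{n\in\mathbb Z}2^n|\{N>2^n\}|\lesssim\Lambda\int N.$$

Let $M_{P'}$ be the dyadic maximal operator relative to $P'$. For $t>\langle u\rangle_{P'}$, nestedness and the Calderón–Zygmund decomposition give
$$|\{N>2t\}|\le t^{-1}u(P'\cap\{u>t\})\le2^d|\{M_{P'}u>t\}|.$$
Hence, by (2.4),
$$\int N\lesssim\int_{P'}M_{P'}u\lesssim\kappa_u\int M(u^{1/2}1_{2P'})^2\lesssim\kappa_uu(18P).\qquad∎$$

## 4. Causal singular integrals

### Strictly causal domination

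**Theorem 4.** *Let $T$ be a causal Calderón–Zygmund operator. Let $f$ be supported in a dyadic cube $Q_0$, and let $\bar f\ge|f|$ be bounded and positive on $Q_0$. Then a.e. on $Q_0$,*
$$|Tf|\lesssim\sum_{Q\in\mathcal S}\langle\bar f\rangle_{Q^+}1_Q+\sum_{R\in\mathcal N}2^{-\delta m_R}\,h_R^{-d}\bar f(R^+)1_R .$$
*Here $\mathcal S$ is a $2$-Carleson family of cubes. The rectangles of $\mathcal N$ with a given shape of eccentricity $m$ are $C(m+1)$-Carleson on the levels of $\langle\bar f\rangle_{R^+}$.*

*Proof.* Steep and flat refer to $\bar f$. We first note that
$$|K(x,y)|\lesssim2^{-\delta m_R}h_R^{-d}\quad\text{on }R\times R^+.\tag{4.1}$$
For $m_R<3$ this is the size bound. Otherwise, move $y$ backwards by $4\cdot2^{-m_R}h_R$ in the direction of the shortest side of $R$. By (2.1) and causality, the kernel vanishes at the new point. The Hölder estimate then gives (4.1).

We build a tree of cubes, starting from $Q_0$.

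If $Q$ is flat, its successors are the cubes $P_k$ in (2.6). The error term there is at most $C\langle\bar f\rangle_{Q^+}1_Q$.

If $Q$ is steep, its successors are all its dyadic children $Q'$. For $x\in Q'$ and $y\in3Q\setminus3Q'$ we have $\ell(Q)/2\le|x-y|_\infty\le2\ell(Q)$. If also $(x,y)\in R\times R^+$, then (2.1) gives $\ell(Q)/4\le h_R\le\ell(Q)$. By causality and (4.1),
$$|T_Qf|\le\sum_{Q'}|T_{Q'}f|+C\sum_{R\subset Q,\ h_R\ge\ell(Q)/4}2^{-\delta m_R}h_R^{-d}\bar f(R^+)1_R .$$

Let $\mathcal S$ consist of the flat cubes of the tree. The sets $Q\setminus\bigcup P_k$ for $Q\in\mathcal S$ are disjoint and have measure at least $|Q|/2$. So $\mathcal S$ is $2$-Carleson, and a.e. point lies in finitely many of its cubes.

At a Lebesgue point where $\bar f>0$, all sufficiently small dyadic cubes containing the point are flat. Thus the recursion terminates at a.e. point of $Q_0$.

This proves the domination, with $\mathcal N$ the family of dyadic rectangles $R$ contained in a steep cube $Q$ with $\ell(Q)\le4h_R$. Each $R$ arises from at most three cubes $Q$. For the packing property, apply Lemma 1 to the rectangles $R^+$ of the given shape, with $m+2$ in place of $m$ and the grandparent of $P$ in place of $P$. ∎

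### The weighted estimate

We show that packing on levels is enough for the sharp bound. The proof freezes the $A_p$ ratio as in [LPR] and uses parallel stopping families as in [H]. On the line, a packing estimate at fixed levels also appears in [WX, Lemma 2.4].

**Proposition 5.** *Let $f\ge0$. Suppose $\mathcal R$ lies in one class and is $\Lambda$-Carleson on the levels of $\langle f\rangle_{R^+}$. Then*
$$\Big\|\sum_{R\in\mathcal R}h_R^{-d}f(R^+)1_R\Big\|_{L^p(w)}\lesssim\Lambda^2[w]^{\max\{1,p'-1\}}\|f\|_{L^p(w)}.$$

*Proof.* We may assume that $\mathcal R$ is finite and that all $f(R^+)>0$. Take $g\ge0$ and normalize $\|f\|_{L^p(w)}=\|g\|_{L^{p'}(w)}=1$. Put
$$\phi_R=\frac{f(R^\sharp)}{\sigma(R^\sharp)},\qquad g_R=\frac{(gw)(R^\flat)}{w(R^\flat)},\qquad s_R=\frac{\sigma(R^\sharp)}{h_R^d},\qquad v_R=\frac{w(R^\flat)}{h_R^d}.$$
Within the class, $s_R$ and $v_R$ are fixed multiples of $\langle\sigma\rangle_{R^\sharp}$ and $\langle w\rangle_{R^\flat}$. By (3.1), $v_Rs_R^{p-1}\le A:=C[w]$.

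*Stopping families.* Construct $\mathcal F\subset\mathcal R$ as follows. Start with the rectangles whose $R^\sharp$ is maximal. Below each selected $F$, select the maximal $R^\sharp\subset F^\sharp$ with $\phi_R>2\phi_F$. Let $\pi R$ be the member of $\mathcal F$ with the smallest $F^\sharp\supset R^\sharp$. Construct $\mathcal G$ and $\pi'$ in the same way from $g_R$ and the sets $R^\flat$.

Then $\phi_R\le2\phi_{\pi R}$ and $g_R\le2g_{\pi'R}$. The stopping children of a set carry at most half its mass, measured by $\sigma$ for $\mathcal F$ and by $w$ for $\mathcal G$. Together with Carleson embedding, this gives
$$\sum_{F\in\mathcal F,\ F^\sharp\subset R^\sharp}\sigma(F^\sharp)\le2\sigma(R^\sharp),\qquad\sum_{\mathcal F}\phi_F^p\sigma(F^\sharp)\lesssim1,\qquad\sum_{\mathcal G}g_G^{p'}w(G^\flat)\lesssim1.\tag{4.2}$$

Split $\mathcal R$ into families $\mathcal R_{ij}$, $i,j\ge0$, according to
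$$2^{-i-1}A<v_Rs_R^{p-1}\le2^{-i}A,\qquad2^{-j}\phi_{\pi R}<\frac{f(R^+)}{\sigma(R^\sharp)}\le2^{1-j}\phi_{\pi R}.$$
Fix $i,j$. Sums over $R$ below run over $\mathcal R_{ij}$.

*Step 1: $\mathcal R_{ij}$ is $C\Lambda$-Carleson on the levels of $s_R$ and of $v_R$.*

Let $\mathcal L=\{R\in\mathcal R_{ij}:t<\langle\sigma\rangle_{R^\sharp}\le2t\}$. If $S\in\mathcal L$ and $\pi S=F$, then $\langle f\rangle_{S^+}\approx2^{-j}\phi_Ft$. So for fixed $F$, these $S$ form a $C\Lambda$-Carleson family. Given $R\in\mathcal L$, apply (3.2) to the maximal such sets $S^\sharp\subset R^\sharp$ to get
$$\sum_{S\in\mathcal L,\ \pi S=F,\ S^\sharp\subset R^\sharp}|S|\lesssim\Lambda t^{-1}\sigma(F^\sharp\cap R^\sharp).$$
Only $F=\pi R$ and those $F$ with $F^\sharp\subset R^\sharp$ contribute. By (4.2), the total is $\lesssim\Lambda t^{-1}\sigma(R^\sharp)\lesssim\Lambda|R|$.

Thus $\mathcal L$ satisfies (3.2), which proves the claim for $s_R$. Each level of $v_R$ meets boundedly many dyadic levels of $s_R$, so the claim for $v_R$ follows.

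*Step 2: for every rectangle $\Omega$,*
$$\Big\|\sum_{100Q_R\subset\Omega}s_R1_{R^\flat}\Big\|_{L^p(w)}\lesssim\Lambda^2(2^{-i}A)^{1/p}\big(\kappa_\sigma\sigma(\Omega)\big)^{1/p},\tag{4.3}$$
$$\Big\|\sum_{100Q_R\subset\Omega}v_R1_{R^\sharp}\Big\|_{L^{p'}(\sigma)}\lesssim\Lambda^2(2^{-i}A)^{1/p}\big(\kappa_ww(\Omega)\big)^{1/p'}.\tag{4.4}$$

Let $N_n=\sum1_{R^\flat}$, summed over the rectangles in (4.3) with $2^n<s_R\le2^{n+1}$. On this family the averages $\langle w\rangle_{R^\flat}$ are mutually comparable. So Step 1 and (3.2) give $\sum_{S^\flat\subset R^\flat}w(S^\flat)\le\Lambda'w(R^\flat)$ within it, where $\Lambda'=C\Lambda$.

Consequently $\tau_k=\sum_{l\ge k}w(N_n\ge l)$ satisfies $\tau_k\le\Lambda'(\tau_k-\tau_{k+1})$. It follows that
$$w(N_n\ge k)\le(1-1/\Lambda')^{k-1}\int N_nw .$$
A sum of distinct powers of $2$ is at most twice its largest term. Hence the left side of (4.3) is at most
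$$2\sum_{k\ge1}\Big\|\sum_n2^n1_{\{N_n\ge k\}}\Big\|_{L^p(w)}\le4\sum_{k\ge1}\Big(\sum_n2^{np}w(N_n\ge k)\Big)^{1/p}\lesssim\Lambda\Big(\sum_{100Q_R\subset\Omega} s_R^pw(R^\flat)\Big)^{1/p}.$$
Since $s_R^pw(R^\flat)\le2^{-i}A\,\sigma(R^\sharp)$, Lemma 3 gives (4.3). The same proof gives (4.4), using $v_R^{p'}\sigma(R^\sharp)\le(2^{-i}A)^{p'-1}w(R^\flat)$.

*Step 3: the pairing.* We have
$$\sum_Rh_R^{-d}f(R^+)\int_Rgw\le2^{2-j}\sum_R\phi_{\pi R}\,g_{\pi'R}\,s_Rw(R^\flat).\tag{4.5}$$
Write $F=\pi R$ and $G=\pi'R$, and split the last sum into three parts.

Suppose $h_F=h_G$. Then $F^\sharp\cap G^\flat=\emptyset$. If $h_R<h_F$, both sets would contain $100Q_R$, so we must have $F=G=R$. Since
$$s_Rw(R^\flat)\le(2^{-i}A)^{1/p}\sigma(R^\sharp)^{1/p}w(R^\flat)^{1/p'},$$
Hölder's inequality and (4.2) bound this part by $C(2^{-i}A)^{1/p}$.

Suppose $h_F>h_G$. Then $100Q_R\subset F^\sharp$, so $F^\sharp$ meets $G^\flat$ and therefore contains $100Q_G$. Any $F'\in\mathcal F$ with $h_{F'}>h_G$ and $F'^\sharp\supset100Q_G$ has $F'^\sharp\supset R^\flat$. Hence $F'^\sharp\supset100Q_R\supset R^\sharp$, and so $F'^\sharp\supset F^\sharp$.

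Thus $G$ determines $F$, and the families $\mathcal G(F)$ of those $G$ that occur with $F$ are disjoint. This part is at most
$$\sum_F\phi_F\int\Big(\sum_{100Q_R\subset F^\sharp}s_R1_{R^\flat}\Big)\Big(\sup_{G\in\mathcal G(F)}g_G1_{G^\flat}\Big)w.$$
By (4.3), Hölder's inequality and (4.2), this is bounded by a constant times
$$\Lambda^2(2^{-i}A\kappa_\sigma)^{1/p}\sum_F\phi_F\sigma(F^\sharp)^{1/p}\Big(\sum_{G\in\mathcal G(F)}g_G^{p'}w(G^\flat)\Big)^{1/p'}\lesssim\Lambda^2(2^{-i}A\kappa_\sigma)^{1/p}.$$

The part with $h_G>h_F$ is symmetric, since $s_Rw(R^\flat)=v_R\sigma(R^\sharp)$. By (4.4) it is $\lesssim\Lambda^2(2^{-i}A)^{1/p}\kappa_w^{1/p'}$.

Finally, $([w]\kappa_\sigma)^{1/p}=[w]^{p'-1}$ and $[w]^{1/p}\kappa_w^{1/p'}=[w]$. Summing (4.5) over $i,j$ completes the proof. ∎

### Proof of Theorem B

Let $f$ be bounded and supported in $Q_0$. Apply Theorem 4 with $\bar f=|f|+\tau1_{Q_0}$, and then apply Proposition 5 to each class of each shape. The constants sum, because $\sum_m2^{-\delta m}(m+1)^{d+3}<\infty$. Letting $\tau\to0$ gives the desired bound for $1_{Q_0}Tf$.

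The hypotheses are translation invariant, so we may take $Q_0=[-2^k,2^k)^d$ and let $k\to\infty$. Density gives the estimate on all of $L^p(w)$.

Optimality for $d=1$ is in [L2, WX]. For $d\ge2$, take $K(x,y)=K_0(y-x)$, where $K_0\not\equiv0$ is real, smooth away from $0$, homogeneous of degree $-d$, supported in the positive orthant, and of mean zero on the sphere. For small $\tau>0$ let
$$w=|x|^{(d-\tau)(p-1)},\qquad f=|x|^{\tau-d}1_{\{|x|<1\}}.$$
Then $[w]\lesssim\tau^{1-p}$, and $|Tf(x)|\gtrsim\tau^{-1}|x|^{-d}$ for large $x$ in a fixed cone. Hence $\|T\|_{L^p(w)}\gtrsim1/\tau$, which forces the exponent to be at least $1/(p-1)$.

The same computation for $T^*$ and $p'$ gives $\|T\|_{L^p(|x|^{\tau-d})}\gtrsim1/\tau$. This weight has characteristic $\lesssim1/\tau$, so the exponent is at least $1$. ∎

## 5. A covering lemma and Theorem A(d)

The following selection argument is in the spirit of [O, FMO].

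**Lemma 6.** *Let $u,\nu,\phi\ge0$, $f=\phi\nu$ and $\lambda>0$. Suppose finitely many sets $X_\alpha,Y_\alpha$ and numbers $h_\alpha>0$ satisfy*
$$u(X_\alpha)\nu(Y_\alpha)^{p-1}\le\beta h_\alpha^{dp},\qquad f(Y_\alpha)\ge\lambda h_\alpha^d,\qquad\sum_{\gamma:\ h_\gamma\le h_\alpha,\ Y_\gamma\cap Y_\alpha\ne\emptyset}h_\gamma^d\le Ch_\alpha^d .$$
*Then $\sum u(X_\alpha)\le2^{p+1}C\beta\lambda^{-p}\int\phi^p\nu$.*

*Proof.* Shrink each $Y_\alpha$ so that $f(Y_\alpha)=\lambda h_\alpha^d$. Put $N_\alpha=\sum_{h_\gamma\le h_\alpha}1_{Y_\gamma}$. Then $\int_{Y_\alpha}N_\alpha f\le Cf(Y_\alpha)$, so the set $Z_\alpha=Y_\alpha\cap\{N_\alpha\le2C\}$ has $f(Z_\alpha)\ge\lambda h_\alpha^d/2$. Hölder's inequality gives
$$u(X_\alpha)\le\beta(2/\lambda)^p\int_{Z_\alpha}\phi^p\nu.$$
The sets $Z_\alpha$ have overlap at most $2C$: at a given point, consider the largest $h_\alpha$ for which $Z_\alpha$ contains it. Summing over $\alpha$ proves the lemma. ∎

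**Corollary 7.** *Fix a shape. For each dyadic rectangle $R$ of that shape, let $Y_R\subset R^+$ satisfy $w(R)\sigma(Y_R)^{p-1}\le\beta h_R^{dp}$. Then for $f\ge0$,*
$$\Big\|\sup_Rh_R^{-d}f(Y_R)1_R\Big\|_{L^{p,\infty}(w)}\lesssim\beta^{1/p}\|f\|_{L^p(w)}.$$

*Proof.* From any finite family of rectangles with $f(Y_R)>\lambda h_R^d$, select the maximal ones. They are disjoint. If $h_S\le h_R$ and $S^+$ meets $R^+$, then $S\subset9R$. Since $|S|/h_S^d$ is constant, Lemma 6 applies with $C=9^d$. ∎

*Proof of Theorem A(d).* Let $p<q<\infty$. By Hölder's inequality and (2.3),
$$w(R)\Big(\int_{R^+}w^{1-q'}\Big)^{q-1}\le w(R)\sigma(R^+)^{p-1}|R^+|^{q-p}\lesssim[w]\,2^{-(q-p)m_R}h_R^{dq}.$$
Apply Corollary 7 with exponent $q$ and $Y_R=R^+$. The bounds are summable over shapes, and $L^{q,\infty}$ is normable. So (2.2) gives the weak type $(q,q)$ for every $q>p$. Marcinkiewicz interpolation gives the strong type. ∎

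## 6. Dimension three: Theorem A(a)

Let $d=3$, $w\in A_p^+$ and $0\le f\in L^p(w)$. Constants may now depend on $[w]$.

By (2.2) and permutation of the coordinates, it suffices to bound
$$\mathcal Mf(x)=\sup_{h\in2^{\mathbb Z}}h^{-3}\sum f(R^+),$$
where the sum runs over the dyadic $R=I_1\times I_2\times I_3\ni x$ with $|I_1|\le|I_2|\le|I_3|=h$. We first treat a fixed shortest side $a=|I_1|$. Steep cubes will then let us sum over $a$.

### A fixed shortest side

Let $B=B_1\times B_2\times B_3$ be a dyadic cube of side $a$, and let $b$ be the left endpoint of $B_2$. For dyadic $h\ge a$, let $J\supset B_3$ be the dyadic interval of length $h$. Define
$$X(B,h)=B_1\times[b-h,\,b+a)\times J,\qquad Y(B,h)=B_1^+\times[b+2a,\,b+4h)\times J^+ .$$
Both sets are unions of dyadic cubes of side $a$. Put
$$A_{a,h}f=h^{-3}f(Y(B,h))\quad\text{on }B.$$
For the rectangles $R\supset B$ with $|I_1|=a\le|I_2|\le|I_3|=h$, the sets $R^+$ lie in $Y(B,h)$. By (2.1) they have overlap at most $2$.

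**Lemma 8.** *Fix $a$ and a set $\mathcal H$ of dyadic numbers $h\ge a$. Suppose $u,\nu\ge0$ satisfy*
$$u(X(B,h))\,\nu(Y(B,h))^{p-1}\le\beta h^{3p}$$
*for all $B$ of side $a$ and all $h\in\mathcal H$. Then for $\phi\ge0$,*
$$\Big\|\sup_{h\in\mathcal H}A_{a,h}(\phi\nu)\Big\|_{L^{p,\infty}(u)}\lesssim\beta^{1/p}\|\phi\|_{L^p(\nu)}.$$

*Proof.* Fix $\lambda>0$ and a dyadic interval $I$ of length $a$. Consider each dyadic square $P\subset\mathbb R^2$ of side $h\in\mathcal H$ such that $A_{a,h}(\phi\nu)>\lambda$ on some cube $B\subset I\times P$. Choose such a $B$ with the largest $b$, and put $X_P=X(B,h)$ and $Y_P=Y(B,h)$. Then
$$(I\times P)\cap\{A_{a,h}(\phi\nu)>\lambda\}\subset X_P,\qquad Y_P\subset I^+\times9P .$$

For each $k\ge0$, only $O(4^k)$ squares $P'$ of side $2^{-k}h$ can have $Y_{P'}\cap Y_P\ne\emptyset$. Since $\sum_k4^k(2^{-k}h)^3\lesssim h^3$, Lemma 6 applies to any finite collection of these squares.

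So the part of the level set in $I\times\mathbb R^2$ has $u$-measure $\lesssim\beta\lambda^{-p}\int_{I^+\times\mathbb R^2}\phi^p\nu$. Now sum over $I$. ∎

### Flat cubes give decay, and steep cubes give packing

We say *$\sigma$-steep* and *$\sigma$-flat* for the notions of Section 3 with $f=\sigma$. For $w$ we use the mirror notion: $Q$ is *$w$-steep* if $\langle w\rangle_{Q^-}<\eta\langle w\rangle_{9Q}$, and *$w$-flat* otherwise.

The weight $\sigma(-\cdot)$ belongs to $A_{p'}^+$, and its dual weight is $w(-\cdot)$. So each of the next two lemmas has a mirror version for $w$.

**Lemma 9.** *Let $a\le r\le h$. Let $Y$ be a rectangle with lower corner $z$, all sides at most $5h$, and one side at most $3a$. Let $Q$ range over the $\sigma$-flat cubes of side $r$ that meet $Y$. Then*
$$\sigma\Big(Y\cap\bigcup2Q\Big)\lesssim(a/r)^\epsilon\,\sigma\big(z+[0,9h]^3\big).$$

*Proof.* By (2.5) and flatness,
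$$\sigma(Y\cap2Q)\lesssim(a/r)^\epsilon\sigma(4Q)\lesssim(a/r)^\epsilon\sigma(Q^+).$$
The sets $Q^+$ have bounded overlap. By (2.1) they lie in $z+[0,9h]^3$. ∎

For a dyadic cube $B$, let $B^{(j)}$ be its $j$th ancestor. Let $j(B)$ be the least $j\ge0$ for which $B^{(j)}$ is $\sigma$-steep, with $j(B)=\infty$ if there is none. Define $i(B)$ in the same way using $w$-steep cubes.

**Lemma 10.** *For $0\le j<\infty$, $1<r<\infty$ and $\psi\ge0$,*
$$\sum_{B:\ j(B)=j}\sigma(2B)^{1-r}\Big(\int_B\psi\sigma\Big)^r\lesssim(j+1)\int\psi^r\sigma,$$
*where $B$ runs over dyadic cubes of all sizes.*

*Proof.* Restrict to one of the boundedly many classes of cubes from Lemma 2. We claim that the cubes with $j(B)=j$ are $C(j+1)$-Carleson on the levels of $\langle\sigma\rangle_{B^\flat}$.

Indeed, for those with $B^{(j)}\subset P$, apply Lemma 1, attaching $B^\flat$ to the steep cube $B^{(j)}$. The remaining cubes $B\subset P$ belong to at most $j$ generations, and so contribute at most $j|P|$.

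Lemma 3 with $\Omega=B^\flat$ now gives $\sum_{S^\flat\subset B^\flat}\sigma(S^\flat)\lesssim(j+1)\sigma(B^\flat)$ within this family. Apply Carleson embedding to the nested sets $B^\flat$, and use $B\subset B^\flat\subset2B$. ∎

### Decomposition of $\mathcal M$

Let $Y_R=R^+$ if $Q_R$ is $w$-flat. Otherwise, let $Y_R$ be the part of $R^+$ covered by $\sigma$-flat cubes of side $h_R$.

For $0\le i,j<\infty$, let $U_a^i$ be the union of the dyadic cubes of side $a$ with $i(B)=i$. Let $V_a^j$ be the union of those with $j(B)=j$. Put
$$H_a^{ij}=1_{U_a^i}\sup_{h\ge2^{\max(i,j)}a}A_{a,h}\big(f1_{V_a^j}\big).$$
We claim that
$$\mathcal Mf\le\sum_{\text{shapes}}\ \sup_R h_R^{-3}f(Y_R)1_R+2\sum_{i,j\ge0}\ \sum_{a\in2^{\mathbb Z}}H_a^{ij}.\tag{6.1}$$

To see this, let $x\in R$ and $y\in R^+\setminus Y_R$, and let $a$ be the shortest side of $R$. The cube of side $h_R$ containing $x$ is $w$-steep, and the one containing $y$ is $\sigma$-steep. So $x\in U_a^i$ and $y\in V_a^j$ for some $i,j\le m_R$. This gives (6.1).

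Apply Lemma 9 to $R^+$, or its mirror version to $R$, with $r=h_R$. Together with (2.3), this gives
$$w(R)\sigma(Y_R)^{p-1}\lesssim2^{-\epsilon\min(1,p-1)m_R}h_R^{3p}.$$
By Corollary 7, the first sum in (6.1) has $L^{p,\infty}(w)$ norm $\lesssim\|f\|_{L^p(w)}$.

### The estimate for each $H_a^{ij}$

Fix $i,j$. With sums over the dyadic cubes $B$ of side $a$, define
$$u_a=\sum_{i(B)=i}\frac{w(2B)}{|B|}1_B,\qquad\nu_a=\sum_{j(B)=j}\frac{\sigma(2B)}{|B|}1_B,\qquad\phi_a=\sum_{j(B)=j}\frac{f(B)}{\sigma(2B)}1_B .$$
The functions $f1_{V_a^j}$ and $\phi_a\nu_a$ have the same integral over every dyadic cube of side $a$. Hence they have the same image under $A_{a,h}$.

Let $h\ge2^{\max(i,j)}a$. Enlarge $X(B,h)$ and $Y(B,h)$ by $a/2$ on every side, obtaining $\tilde X$ and $\tilde Y$. Let $z'$ be the upper corner of $\tilde X$ and $z$ the lower corner of $\tilde Y$. Then $z-z'=(0,0,h-a)$.

The cubes $2B'$, for $B'\subset Y(B,h)$ dyadic of side $a$, lie in $\tilde Y$ and have bounded overlap. If $j(B')=j\ge1$, then $B'^{(j-1)}$ is $\sigma$-flat. So Lemma 9 with $r=2^{j-1}a$ gives
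$$\nu_a(Y(B,h))\lesssim2^{-\epsilon j}\sigma\big(z+[0,9h]^3\big).$$
For $j=0$ this holds trivially. In the same way,
$$u_a(X(B,h))\lesssim2^{-\epsilon i}w\big(z'-[0,9h]^3\big).$$

By (2.3), Lemma 8 applies with $\beta=C2^{-\epsilon(i+(p-1)j)}$. Therefore
$$\|H_a^{ij}\|_{L^{p,\infty}(u_a)}\lesssim\beta^{1/p}\|\phi_a\|_{L^p(\nu_a)}.\tag{6.2}$$
Moreover, Lemma 10 with $\psi=f/\sigma$ and $r=p$ gives
$$\sum_a\|\phi_a\|^p_{L^p(\nu_a)}\lesssim(j+1)\|f\|_{L^p(w)}^p.\tag{6.3}$$

### Summation over the shortest side

Let $w(E)<\infty$ and fix $1<r<p'$. Summing again over cubes of side $a$, put
$$g_a=\sum_{i(B)=i}\frac{w(E\cap B)}{w(2B)}1_B .$$
Then $0\le g_a\le1$. The mirror version of Lemma 10 with $\psi=1_E$ gives
$$\sum_a\int g_a^ru_a\lesssim(i+1)w(E).\tag{6.4}$$

The function $H_a^{ij}$ is constant on dyadic cubes of side $a$. Hence
$$\begin{aligned}\int_EH_a^{ij}w=\int H_a^{ij}g_au_a&\le p'\|H_a^{ij}\|_{L^{p,\infty}(u_a)}\int_0^1u_a(g_a>t)^{1/p'}dt\\&\lesssim\|H_a^{ij}\|_{L^{p,\infty}(u_a)}\Big(\int g_a^ru_a\Big)^{1/p'}.\end{aligned}$$
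The last step uses Chebyshev's inequality and $r<p'$.

By Hölder's inequality in $a$ and (6.2)–(6.4),
$$\int_E\sum_aH_a^{ij}\,w\lesssim2^{-\epsilon(i+(p-1)j)/p}(i+1)^{1/p'}(j+1)^{1/p}\,\|f\|_{L^p(w)}\,w(E)^{1/p'}.$$
This is summable over $i$ and $j$. Taking for $E$ the bounded subsets of a level set shows that the second sum in (6.1) also has $L^{p,\infty}(w)$ norm $\lesssim\|f\|_{L^p(w)}$. This proves Theorem A(a). ∎

## 7. The counterexamples

Both examples use the following observation. Let $v>0$ on $\mathbb R^k$, with $\log v$ Lipschitz, and suppose that
$$v\big(z-[0,h]^k\big)\Big(\int_{z+[0,h]^k}v^{1-p'}\Big)^{p-1}\lesssim h^{(k+1)p}\qquad(z\in\mathbb R^k,\ h\ge1).\tag{7.1}$$
Then $w(x)=e^{x_{k+1}}v(x_1,\dots,x_k)$ belongs to $A_p^+(\mathbb R^d)$ for every $d\ge k+1$.

Indeed, for $h\le1$ the weight is comparable to a constant on the two cubes. For $h\ge1$, combine (7.1) with
$$\int_{-\infty}^ce^t\,dt\,\Big(\int_c^\infty e^{-t/(p-1)}dt\Big)^{p-1}=(p-1)^{p-1}.$$
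The unused variables do not change the characteristic.

### Proof of Theorem A(c)

Take $k=1$ and
$$w(x)=e^{x_2}(1+|x_1|)^{2p-1}.$$
If $|z|>2h$, the left side of (7.1) is comparable to $h^p$. If $|z|\le2h$, it is $\lesssim h^{2p}$, because $v^{1-p'}$ is integrable. So $w\in A_p^+$.

Let $f$ be the indicator of $[0,1]^2\times[-N,N]^{d-2}$. Then $\|f\|_{L^p(w)}^p\approx N^{d-2}$.

Suppose $-N/4\le x_1\le-1$, $-1\le x_2\le0$, and $|x_l|\le N/2$ for $l>2$. The choice $h=2|x_1|$ gives $M^+f(x)\ge(2|x_1|)^{-2}$. Hence
$$\|M^+f\|_{L^p(w)}^p\gtrsim N^{d-2}\int_1^{N/4}\frac{dt}t .$$
Letting $N\to\infty$ proves the claim. ∎

### Proof of Theorem A(b)

Take $k=3$. Write $s=x_1+x_2$, $\bar s=1+|s|$ and $\rho=\bar s+|x_3|$, and let
$$v=\rho^{4p-1}\,\bar s^{\,-p-1},\qquad w=e^{x_4}v .$$
Concentration along an antidiagonal is also used in Wang's two-weight example [W].

*Verification of (7.1).* Let $s_0,\bar s_0,\rho_0$ be the values at $z$. On the two cubes, $|s-s_0|\le2h$ and $|\rho-\rho_0|\le3h$.

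Suppose first that $\rho_0>6h$. Then $\rho\approx\rho_0$, and this factor cancels in (7.1). If $|s_0|>4h$, the product is comparable to $h^{3p}$. Otherwise it is $\lesssim h^2\cdot h^{3(p-1)+p+1}=h^{4p}$.

Now suppose that $\rho_0\le6h$. Use the coordinates $(x_1,s,x_3)$. For fixed $s$, the $x_1$-section of either cube has length at most $|s-s_0|$. Also $\int_{\mathbb R}v^{1-p'}dx_3\approx\bar s^{\,-p'-1}$. So the left side of (7.1) is at most a constant times
$$h^{4p}\int_{-\infty}^{s_0}(s_0-s)\,\bar s^{\,-p-1}ds\ \Big(\int_{s_0}^\infty(s-s_0)\,\bar s^{\,-p'-1}ds\Big)^{p-1}.$$
For $s_0\le0$, the two integrals are $O(\bar s_0^{\,1-p})$ and $O(\bar s_0)$. For $s_0>0$, they are $O(\bar s_0)$ and $O(\bar s_0^{\,1-p'})$. In both cases the product is $O(h^{4p})$. Thus $w\in A_p^+$.

*Failure of the weak type.* For $n\ge1$ put $N=2^{4n+2}$ and $\lambda=2^{-12n}$. Let
$$E=\{y:\ y_1+y_2,\ y_3,\ y_4\in[0,1],\ \ |y_l|\le N\text{ for }l=1\text{ and }l>4\}.$$
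Then $w(E)\approx N^{d-3}$.

For each integer $j$ with $3n\le j\le4n$, put $U=2^j$ and $S=\lambda U^4$. Then $1\le S\le U\le N/4$. Define
$$D_j=\{x:\ -2S<s<-S,\ \ -2U<x_3<-U,\ \ -1<x_4<0,\ \ |x_l|<N/4\text{ for }l=1\text{ and }l>4\}.$$
These $n+1$ sets are disjoint, and
$$w(D_j)\approx N^{d-3}\cdot SU\cdot U^{4p-1}S^{-p-1}=N^{d-3}\lambda^{-p}.$$

Let $x\in D_j$ and $h=3U$. Consider the points $y$ satisfying
$$y_1-x_1\in[0,S],\qquad y_1+y_2,\ y_3,\ y_4\in[0,1],\qquad y_l-x_l\in[0,h]\quad(l>4).$$
For these points,
$$y_2-x_2=(y_1+y_2)-s-(y_1-x_1)\in[0,2S+1]\subset[0,h].$$
So they all lie in $E\cap(x+[0,h]^d)$, and they form a set of measure $Sh^{d-4}$. Therefore $M^+1_E(x)\ge S/h^4=\lambda/81$.

It follows that
$$\lambda^p\,w\big(\{M^+1_E\ge\lambda/81\}\big)\gtrsim(n+1)\,w(E).$$
Letting $n\to\infty$ completes the proof. ∎
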